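\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Curvature obstructions in dimension five]{Non-negative curvature obstructions and finiteness in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

We know of only two obstructions to non-negative sectional curvature on a closed simply connected manifold: Gromov's bound on the Betti numbers \cite{Gr}, and the index theoretic ones, which see only the scalar curvature. Grove, Verdiani, Wilking and Ziller \cite{GVWZ} found another on the Brieskorn varieties $M^{2n-1}_d$, but it applies only to metrics invariant under a cohomogeneity one action. One of their examples, the Kervaire $9$-sphere, has since been reported to carry positive curvature \cite{CDNZ}.

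In this paper we give an obstruction which needs no symmetry. It concerns the size of the torsion in homology, which Gromov's theorem does not control.

\begin{main}
For every $D$ there is a constant $c(D)$ such that every closed simply connected Riemannian $5$-manifold $M$ with $\sec\ge -1$ and $\diam\le D$ satisfies
$$|\operatorname{Tor}H_2(M;\Z)|\le c(D).$$
These manifolds fall into finitely many diffeomorphism types. In particular, only finitely many closed simply connected $5$-manifolds admit non-negative, or almost non-negative, sectional curvature.
\end{main}

No bound on the volume and no upper curvature bound is assumed. The simplest manifolds which are excluded are again Brieskorn varieties. For $q$ prime to $3$, let $\Sigma_q\subset\C^4$ be given by
$$z_0^q+z_1^3+z_2^3+z_3^3=0,\qquad |z_0|^2+\dots+|z_3|^2=1 .$$

\begin{main}
The manifolds $\Sigma_q$ are simply connected rational homology spheres with positive Ricci curvature, and their total Betti number is at most $6$ over every field. All but finitely many of them admit no metric of non-negative sectional curvature, and do not even admit almost non-negative curvature.
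\end{main}

Five is the largest dimension in which such a finiteness theorem can hold. There are infinitely many simply connected non-negatively curved $6$-manifolds \cite{GZ}, even up to rational homotopy equivalence \cite{To}. In dimension four, finiteness up to homeomorphism follows from the theorems of Gromov and Freedman. If the curvature is bounded on both sides, finiteness in dimension five is due to Tuschmann \cite{Tu} and Fang--Rong \cite{FR}, see also \cite{PT}. Their proofs use the local torus actions of Cheeger--Fukaya--Gromov, which are not available under a lower bound alone. Notice also that torsion in higher degrees is not bounded: for $n\ge4$ even, $H_{n-1}(M^{2n-1}_d)=\Z_d$, and these manifolds have almost non-negative curvature \cite{ST}.

Our constant is not effective. We do not know whether the torsion of $H_2$ is bounded in higher dimensions, and we do not decide the question of \cite{GVWZ} for the remaining Kervaire spheres.

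\bigskip

The proof is by contradiction. Let $M_i$ converge to an Alexandrov space $X$, with regular fiber $F$. We show that the torsion of $H_2(M_i,F)$ stays bounded, and that $F$ contributes at most one large cyclic group to $H_2(M_i)$. (When $X$ is a disc, $F$ is replaced by a singular fiber.) This is a contradiction, since large torsion in $H_2(M_i)$ comes in pairs. Most of the work goes into excluding singular fibers which are possible topologically, such as the cusp fibers of elliptic surfaces.

We rely on the rescaling method of Shioya and Yamaguchi \cite{SY,Y3}. The closest earlier work is Yamaguchi's study of collapsing $4$-manifolds \cite{Y2}. The idea of recording the fibers by a complex of sheaves on $X$ goes back to Alesker \cite{Al}, and their relation to extremal subsets was studied by Fujioka \cite{F2}. Our use of gradient flows follows \cite{KPT}. The count of fixed points in Section 2 is in the spirit of \cite{HK}, and Lemma \ref{parallel} is related to the results on souls of codimension two in \cite{Li,RW}.

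Section 1 sets up the cohomology of a collapsing sequence. Sections 2, 3 and 4 treat fibers of dimension one, two and three. In Section 5 we treat collapse to an interval and prove Theorems A and B.

\section{Collapsing sequences and their cohomology}

We use the basic theory of Alexandrov spaces as in \cite{BGP,Pe,PP,Pt,K2}, in particular the stability, fibration, doubling, splitting and soul theorems. We write $T_x$ and $\Sigma_x$ for the tangent cone and the space of directions, $K\Sigma$ for the cone over $\Sigma$, and $DX$ for the double of $X$ (or $X$ itself if $\partial X=\emptyset$). A map is \emph{short} if it is $1$-Lipschitz. The following facts will be used often.

The points where $T_x$ does not split off $\R^{j+1}$ form a set of dimension at most $j$. The strained points form a connected open dense set, whose complement has codimension at least two away from $\partial X$. The \emph{manifold part} $X^*$ consists of the points where $X$ is a topological manifold, possibly with boundary. Its complement has codimension at least three, and we call $X$ \emph{orientable} if $X^*$ is. A non-collapsed limit of Riemannian manifolds is a manifold whose spaces of directions are spheres \cite{K1}.

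A closed subset $Z$ is \emph{extremal} if it is preserved by the gradient flows of distance functions. It is then preserved by the flows of all semiconcave functions, the pair $(X,Z)$ is locally conical, and the closure of a difference of extremal subsets is extremal.

A non-negatively curved space with disconnected boundary is a product with an interval. If it is non-compact and its boundary is compact and non-empty, it is a product with a half line. A compact space has non-zero top homology mod $2$ if and only if it has no boundary, and in this case its convex functions are constant.

\subsection*{Limits and cores}
Fix a non-principal ultrafilter $\omega$. All limits are taken along $\omega$, and statements about sequences are meant for $\omega$-almost all $i$.

A \emph{limit} is an Alexandrov space $X$ of dimension $k\ge1$, together with oriented Riemannian $5$-manifolds $M_i$ with a common lower curvature bound which converge to it in the pointed Gromov--Hausdorff topology. We put $m=5-k$. If $X$ is non-compact, we require that the curvature bounds tend to zero. In place of completeness we then only ask that balls of any fixed radius about the base points are eventually relatively compact. This suffices for the local results which we quote, and allows us to pass to covers of large balls. Tangent cones, asymptotic cones and other limits of rescaled limits are again limits for a diagonal sequence, which we always choose slowly enough.

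Critical point theory attaches to $X$ several sequences of compact manifolds, well defined up to isotopy. We omit the index $i$.
\begin{itemize}
\item The \emph{core $B_x$ at} $x\in X$ is a ball of small fixed radius about points converging to $x$. Its boundary is $L_x$.
\item The \emph{core $W$ of} $X$ is a ball of large fixed radius, or all of $M_i$ if $X$ is compact. Thus $B_x$ is the core of $T_x$, and for non-compact $X$, $W$ is the core at the vertex of the asymptotic cone.
\item If $X=\R^j\times Y$ with $Y$ non-compact, $W$ is homotopy equivalent to its \emph{slice} $V$. This is an oriented $(5-j)$-manifold lying over a large ball in $Y$.
\item The \emph{regular fiber} $F$ is a fiber of a smoothed $k$-strainer map. It is a closed connected oriented $m$-manifold with virtually nilpotent fundamental group \cite{Y1,FY}. At strained points $B_x\simeq F$.
\end{itemize}
All of these have bounded Betti numbers, by \cite{Gr} or \cite{Y3}.

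\subsection*{Cohomology}
Let $R$ be the ultrapower of $\Z$, and let $\K$ be a field which is an $R$-algebra. For a sequence $A$ of spaces or pairs, let $h^*(A)$ be the cohomology of $\big(\prod_\omega C^*(A_i;\Z)\big)\otimes_R\K$, and put $b_q(A)=\dim h^q(A)$. Since $R$ is a B\'ezout domain, these cochain modules are flat. So we have the usual exact sequences, products and universal coefficients, and Poincar\'e duality when the Betti numbers are bounded. Unless a finite field $\F_\ell$ is mentioned, \emph{$\K$ has characteristic zero}.

For the fraction field $\K_0$ of $R$ we get the rational Betti numbers, and every $b_q$ takes its smallest value there. On the other hand, if $q_i\to\infty$, then $(q_i)\in R$ lies in a prime ideal disjoint from $\Z\setminus 0$, and so it vanishes in some $\K$. In this way the fields $\K$ detect unbounded torsion.

We call a number \emph{stable} if it is the same for all $\K$ of characteristic zero. If a fixed finite group acts on $A$ and $b_q(A)$ is stable, then so is the dimension of each isotypic part, since each is smallest for $\K_0$. In particular, stability descends from regular covers of bounded degree.

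Triangulate $M_i$ with mesh tending to zero. For compact $K\subset X$, let $K_i^\epsilon$ be the union of the simplices within $\epsilon$ of $K$, and put
$$\cC^*(K)=\varinjlim_{\epsilon\to0}\ \Big(\prod\nolimits_\omega C^*(K_i^\epsilon;\Z)\Big)\otimes_R\K .$$
This is continuous in $K$ and satisfies the Mayer--Vietoris property, with surjective restriction maps. So it defines a complex of c-soft sheaves on $X$. We write $h^*(U)$ for its hypercohomology on $U\subset X$, and $\cH^q$ for its cohomology sheaves. Then $\cH^0=\K$, $\cH^q_x=h^q(B_x)$ and $h^*(X)=h^*(W)$. There is a Leray spectral sequence $H^p(U;\cH^q)\Rightarrow h^{p+q}(U)$, also for pairs and for compact supports.

Cup product and the fundamental class map $\cC$ to its Verdier dual, shifted by $5$. On stalks this map is Lefschetz duality for $(B_x,L_x)$, so it is a quasi-isomorphism. Hence, for closed $Z\subset X$ and also for $\K=\F_\ell$,
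\begin{equation}\label{dual}
h^q(X,X\setminus Z)\cong h_c^{5-q}(Z)^* .
\end{equation}

\subsection*{Blowing up}
The following rescaling theorem is \cite[Theorem 3.2]{Y3}. A proof is also given in \cite[\S3]{F1}.

\begin{thm}\label{rescale}
For $x\in X$ there are $r>0$, $\hat x_i\to x$ and $\delta_i\to0$ such that the distance from $\hat x_i$ has no critical values in $(\delta_i,r]$. Moreover, either $\delta_i=0$, or $(\delta_i^{-1}M_i,\hat x_i)$ converges to a space $Y$ with $\dim Y>k$.
\end{thm}

In the first case $B_x$ is a disc. In the second we call $Y$ the \emph{blow-up} at $x$. It is a non-compact limit with core $B_x$. We always apply the theorem to the cone $T_x$. Shortest paths from $\hat x_i$ then give rise to rays in $Y$ whose angles at infinity are at least the corresponding angles in $T_x$. So $Y$ splits off every Euclidean factor of $T_x$, and its asymptotic cone has dimension at least $k$.

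Let $Y$ be any non-compact limit, with asymptotic cone of dimension $k'$. For a ray $\gamma$, let $b_\gamma=\lim (|\gamma(t)\,\cdot|-t)$ be its concave Busemann function. Choose a minimal non-empty compact set $C$ of the form $\bigcap_\gamma\{b_\gamma\ge c_\gamma\}$. By minimality, every $b_\gamma$ is constant on $C$. So $C$ is the maximum set of the concave function $\inf_\gamma (b_\gamma-b_\gamma(C))$. The gradient flow of this function is a homotopy through short maps fixing $C$, which ends in the Sharafutdinov retraction $\Psi\colon Y\to C$. Every extremal subset $Z$ deformation retracts onto $Z\cap C$. Since $\Psi$ is short, $Z\cap C$ is extremal in $C$.

At a point outside $C$, some ray makes an obtuse angle with all shortest paths to $C$. So the distance from $C$ has no critical points. At a point of $C$, all rays make an angle $\ge\pi/2$ with $C$. At a regular point of $C$ their directions therefore lie in the normal space of directions, and they map onto the link of the asymptotic cone by a short map. Hence
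\begin{equation}\label{C}
h^*(Y)=h^*(C),\qquad \dim C\le\dim Y-k'.
\end{equation}
By downward induction on $k$ it follows that, for all coefficient fields,
\begin{equation}\label{vanish}
\cH^q=0\quad\text{for } q>m .
\end{equation}
In particular, \eqref{dual} shows that $h^1(X;\F_\ell)=h^1(X^*;\F_\ell)$, also relative to an open subset.

\begin{lem}\label{index}
For $y$ near $x$, the image of $\pi_1B_y\to\pi_1B_x$ has bounded index, and $\cH^1_x\to\cH^1_y$ is injective. The sets $\{x: b_1(B_x)\le j\}$ are extremal, and $b_1(B_x)$ is constant on the interior of a shortest path.
\end{lem}

\begin{proof}
The group $\pi_1B_x$ is generated by loops whose lengths tend to zero with $i$. If the index is at least $J$, then $J$ different cosets are represented by words of length at most $J$ in these loops. The corresponding lifts of $B_y$ to the universal cover of $B_x$ are disjoint, and lie in a ball whose radius does not depend on $J$. Volume comparison now bounds $J$, and injectivity follows.

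Thus the rank of $\cH^1$ is lower semicontinuous, and a section of $\cH^1$ along a path which vanishes at one point vanishes identically. The gradient flows of distance functions on $M_i$ are uniformly Lipschitz and converge to those on $X$ \cite[\S2]{Pt}. Let $\alpha$ be a gradient curve in $X$. Pulling back a class in $\cH^1_{\alpha(t)}$ by the flows gives a section of $\cH^1$ along $\alpha|_{[0,t]}$. So the rank does not increase along $\alpha$. Finally, a shortest path is a gradient curve in both directions.
\end{proof}

We call a pair $(W,A)$ \emph{$1$-connected} if $A$ is connected and $\pi_1A\to\pi_1W$ is onto.

\begin{cor}\label{basic}
\begin{itemize}
\item[a)] If $k\ge2$, then $(B_x,L_x)$ is $1$-connected.
\item[b)] If $T_x$ is a half space, with slice $V$, then $h^m(V)=0$. Either $(V,F)$ is $1$-connected, or $V$ has a double cover which is trivial on the boundary and homotopy equivalent to $F$. In the second case we call $V$ a \emph{mirror}.
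\item[c)] If $T_x=\R^{k-2}\times KS^1$, then $\cH^m_x\neq0$.
\end{itemize}
\end{cor}

\begin{proof}
If the pair in (a) or (b) is not $1$-connected, the cover belonging to the image subgroup has bounded degree and disconnected boundary. In (a) this contradicts $h^4=0$. In (b) the limit of the cover is $\R^k$, which gives the description. Also $h^m(V)^*\cong h^1(V,F)=0$ by Lemma \ref{index}.

In (c), the boundary of the slice $V$ fibers over $S^1$. The resulting class $\theta\in h^1(\partial V)$ vanishes on $F$, so it does not extend to $V$. Hence $h^m(V)^*\cong h^2(V,\partial V)\ne0$.
\end{proof}

The first Stiefel--Whitney class of $X^*$ defines a class in $h^1(X^*;\F_2)=h^1(W;\F_2)$. So a non-orientable limit has an \emph{orientation cover}, which is the limit of double covers and is orientable.

A non-compact limit $Y$ has virtually abelian fundamental group. Hence it has a cover of bounded degree which is orientable, and which either is simply connected or has $H^1(Y;\Z)\neq0$. In the last case the infinite cyclic cover of $Y$ splits as $\R\times Y'$ along the preimage of $C$. Then $(W,\partial W)$ is homotopy equivalent to a mapping torus with fiber $(V,\partial V)$, where $V$ is the slice of $\R\times Y'$. If $(W,\partial W)$ is $1$-connected, so is $(V,\partial V)$. The same holds with slices in place of cores.

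We also need to compare a cone with the scales below it.

\begin{lem}\label{scales}
Let the limit $T$ be a cone of dimension $k<5$, with core $W$ and regular fiber $F$. There are non-compact limits $Y_l$ of dimension $>k$ which converge to a $k$-dimensional cone $T'$, with the following properties.
\begin{itemize}
\item[a)] The core of $Y_l$ is $W$, and for large $l$ the unit ball already has this topology. As for the blow-up, $Y_l$ contains rays whose angles at infinity are at least those in $T$.
\item[b)] The regular fiber of $T'$ is isotopic to $F$ in $W$.
\item[c)] If $T$ has no boundary, neither has $T'$.
\end{itemize}
If $h^m(W)\ne0$, one can take for $T'$ the asymptotic cone of the blow-up.
\end{lem}

\begin{proof}
For small $\epsilon>0$, let $t_i$ be the largest $t\le r$ for which $(t^{-1}M_i,\hat x_i)$ has distance at least $\epsilon$ from all non-negatively curved spaces of dimension $\le k$. The limit $Y_\epsilon$ at this scale has dimension $>k$, and $\lim t_i/\delta_i\to\infty$ as $\epsilon\to0$. Let $T'$ be the asymptotic cone of a limit of the $Y_\epsilon$ as $\epsilon\to0$. Suitable rescalings $Y_l$ of the $Y_\epsilon$ converge to $T'$, and (a) holds.

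At each scale $t\in[t_i,r]$, the manifold is $\epsilon$-close to a space of dimension $\le k$. Because of the rays in (a), these spaces lie in a fixed compact family of $k$-dimensional spaces. By compactness, each has a $k$-strained point in its unit ball with a strainer of definite length. Any two such points are joined by a path of strained points, again with strainers of definite length. So for small $\epsilon$ the regular fibers at the scales $t$ and $2t$ are isotopic, and (b) follows by induction. Similarly, if the boundary meets the unit ball at scale $t$, then by the stability theorem it does so at scale $2t$. This gives (c).

If $h^m(W)\neq0$, then by \eqref{vanish} every limit at a scale $\gg\delta_i$ has dimension $k$. So each $Y_\epsilon$ is a rescaling of the blow-up.
\end{proof}

Thus for large $l$ there is a connected open set $P\subset Y_l$, the preimage of a ball under a $k$-strainer map, with $h^*(Y_l,P)=h^*(W,F)$.

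\section{Circle fibers}

Let $k=4$. The blow-ups are not collapsed and have $\dim C\le1$. So each core $B_x$ is contractible or a homotopy circle. The set $Z$ of points with contractible core plays the role of the fixed point set of a circle action. By Lemma \ref{index} it is extremal, and $\cH^1$ is the orientation sheaf of $X\setminus Z$, extended by zero. By Corollary \ref{basic}, $\partial X\subset Z$, and $Z_0=Z\setminus\partial X$ has dimension at most one.

Suppose that $X$ is orientable. Then its spaces of directions are $3$-balls or rational homology $3$-spheres. So $X$ is a manifold with boundary outside a discrete set of interior points, and $DX$ is a rational homology manifold. For $z\in Z$, the spectral sequence on a punctured ball gives
$$\chi(\Sigma_zZ)=\chi(L_z)=2 .$$
Now $\Sigma_zZ$ is the disjoint union of $\partial\Sigma_z$, which is empty or a $2$-sphere, and the finite set $\Sigma_z\bar Z_0$. Hence $Z_0$ is a closed extremal subset with exactly two directions at each of its points.

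The next lemma states a property of $S^3/S^1$ for which we have no circle action at our disposal.

\begin{lem}\label{right}
Let $T=\R\times K\Sigma$ be a $4$-dimensional limit without boundary whose vertex lies in $Z$. Then for each $b\in\Sigma$ there is at most one $a\in\Sigma$ with $|ab|\ge\pi/2$.
\end{lem}

\begin{proof}
Suppose there are two such points $a,a'$, and apply Lemma \ref{scales}. We have $Y_l=\R\times Y$ and $T'=\R\times K\Sigma'$, and we suppress the factor $\R$. Thus $Y$ is a contractible topological $4$-manifold, and $(Y,o)$ is as close as we like to the cone over a closed surface $\Sigma'$. The ball $B(o,2)$ is contractible. There are rays $\gamma_a,\gamma_{a'},\gamma_b$ from $o$ whose angles at infinity are at least the distances in $\Sigma$.

Let $U\subset Y$ be the part lying over those points of the cone which have norm between $1/4$ and $6$ and make an angle $>\pi/4$ with $\gamma_b$. The cone is orientable, since its core is contractible, and it meets $Z$ only in the vertex. So $\cH^1$ is constant on this part of the cone, whose $H^2$ vanishes. By the spectral sequence, the regular fibers are non-zero in $H_1(U;\Q)$. Thus near each point well inside $U$ there is a very short loop which is essential in $U$.

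Let $D_0=\{b_{\gamma_b}\ge b_{\gamma_b}(o)\}$. It contains $\gamma_a$ and $\gamma_{a'}$, and its points at distance between $1/2$ and $5$ from $o$ lie well inside $U$. We run the Cheeger--Gromoll construction: as long as $D_j$ has boundary, let $D_{j+1}$ be the maximum set of the concave function $\rho_j=|\partial D_j\,\cdot|$ on $D_j$.

Every superlevel set $D$ of some $\rho_j$ contains rays asymptotic to $\gamma_a$ and $\gamma_{a'}$ from each of its points. It is the image of a short retraction $\Pi$, homotopic to the identity through short maps fixing $D$. Suppose that $w\in D$ and $|ow|=1$, and let $c$ be a short essential loop near $w$. Then $\Pi(c)$ is a short loop in $D$ which is essential in $U$. Since $c$ bounds in $B(o,2)$, the loop $\Pi(c)$ bounds in $D\cap B(o,5)$. Therefore $D$ meets $B(o,1/2)$.

The distance from $o$ to a superlevel set depends continuously on the level, so all superlevel sets meet $B(o,1/2)$. In particular each maximum is attained. The construction ends with a contractible convex set $S$ without boundary, of dimension at most three, which contains a short loop essential in $U$.

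If $\dim S\le2$, then $S$ is a line, or a plane whose total angle at infinity is bounded below in terms of $|aa'|$. Such spaces are uniformly locally contractible, a contradiction.

If $\dim S=3$, then $S$ is a locally finite cycle mod $2$ of codimension one, and so it separates $Y$. But $Y\setminus S$ is connected. Indeed, a point of $D_j\setminus D_{j+1}$ is joined outside $D_{j+1}$ to $\partial D_j$ by a shortest path, and from there to a nearby point outside $D_j$. Repeating this, we reach the horoball $Y\setminus D_0$, which is connected.
\end{proof}

In particular $\diam\Sigma\le\pi/2$. The lemma applies to $\Sigma_v\Sigma_z$ whenever $z\in Z_0$ and $v\in\Sigma_zZ_0$. Indeed, $\R\times K(\Sigma_v\Sigma_z)$ is a limit of rescalings at points of $Z_0$, so its vertex lies in $Z$ by Lemma \ref{index}.

For $A\subset\Sigma_z$, let $A^*$ be the set of directions at distance $\ge\pi/2$ from $A$.

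\begin{lem}\label{point}
Let $Y$ be the double of a non-compact orientable $4$-dimensional limit, with $C$, $\Psi$ and $Z_0$ doubled accordingly. Let $\{z\}$ be a component of $Z_0\cap C$, and put $A=\Sigma_zC$.
\begin{itemize}
\item[a)] If $\dim C\ge1$, then $\dim A^*\le1$.
\item[b)] If $\dim C\ge2$, then $T_zY=\R\times T_zC$, and $z$ is an interior extremal point of the $3$-dimensional space $C$.
\end{itemize}
\end{lem}

\begin{proof}
The component $Z_1$ of $Z_0$ through $z$ is mapped to $z$ by $\Psi$. So $|wo|\ge|zo|$ for all $w\in Z_1$ and $o\in C$. Hence the two directions $z_\pm$ of $Z_1$ at $z$ lie in $A^*$. Since $Z_1$ is extremal, $z$ is critical for the distance from each $o\in C$, and therefore $|az_\pm|=\pi/2$ for all $a\in A$.

Let $b\in A^*$ with $0<|bz_+|<\pi$. By comparison, each direction from $z_+$ to $b$ makes an angle $\ge\pi/2$ with each direction from $z_+$ to a point of $A$. By Lemma \ref{right}, all such $b$ lie in a single direction from $z_+$. This proves (a).

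If $A$ has two points, the lemma shows that there is no such $b$. So $z_\pm$ are antipodal, $T_zY=\R\times K\Sigma$ with $\Sigma$ a $2$-sphere, $A\subset\Sigma$, and $A^*=\{z_\pm\}$.

Let $\sigma$ be a $2$-sphere in $Y$ which approximates the copy of $\Sigma$ at a small distance $r$ from $z$. It links $Z_1$, and it lies in
$$\Omega=\{w: |wo|<|zo| \text{ for some } o\in C\}.$$
The set $\Omega$ misses $Z_1$ and is preserved by the Sharafutdinov flow. So this flow moves $\sigma$ into $C\setminus z$ within $B(z,2r)\setminus Z_1$. Thus $H_2(A)\neq0$, that is, $A=\Sigma$. Finally, $\diam\Sigma\le\pi/2$.
\end{proof}

\begin{prop}\label{high}
Let $Y$ be a non-compact, orientable, simply connected limit of dimension $4$ or $5$, such that $(W,\partial W)$ is $1$-connected. Then $b_2(W)\le1$.
\end{prop}

\begin{proof}
Let $\dim Y=5$. Then $W$ is homotopy equivalent to a soul $S$. Since $H_4(W;\F_2)=0$, we have $\dim S\le3$. The claim is clear if $S$ is a manifold. Otherwise $A=\Sigma_pS$ is a projective plane for some $p\in S$.

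Blowing up the retraction onto $S$ gives a short retraction $\psi\colon T_pY\to KA$. If $|va|<\pi/2$ for some $a\in A$, then $|\psi(v)-ta|\le|v-ta|<t$ for large $t$, and so $\psi(v)\ne0$. Hence $A$ is a retract of $\Sigma_p\setminus A^*$. Since $A$ has no boundary, all distances between $A$ and $A^*$ equal $\pi/2$. Looking from a regular point of $A$, we see that $\dim A^*\le1$. As $\Sigma_p$ is a $4$-sphere, Alexander duality gives $H_1(\Sigma_p\setminus A^*;\Z)=0$. This contradicts $H_1(A;\Z)=\Z_2$.

Now let $\dim Y=4$. By the spectral sequence,
$$b_2(W)\le b_2(Y)+\dim H^1(Y,Z).$$
If $\partial Y$ is disconnected, then $Y$ is the product of an interval and a contractible $3$-manifold. If $\partial Y$ is compact and non-empty, then $Y$ is the product of a half line and a homotopy $3$-sphere. In both cases the extremal set $Z_0$ must be empty, and the claim follows.

Otherwise $DY$ is simply connected. The group $H^1(Y^*;\F_2)$ relative to the end injects into $h^1(W,\partial W;\F_2)=0$. By Mayer--Vietoris it also vanishes for the double, and by duality $H_3(DY;\F_2)=0$. So the soul of $DY$ has dimension at most two, and $b_2(Y)\le b_2(DY)\le1$. It remains to prove the following claim.

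\emph{If the double of $Z_0$ is disconnected, then it has two components and $DY$ is contractible.}

We work in the double, and count the components of $Z_0\cap C$. The claim is clear if $\dim C\le1$. If $\dim C=2$, no component is a point by Lemma \ref{point}. So $C$ is a disc, and the components are boundary arcs ending in corners of angle $\le\pi/2$. There are at most four such corners.

Let $\dim C=3$. Suppose that $Z_0\cap C$ contains an arc. At a generic point of the arc, the tangent cones of $Y$ and $C$ split off a common line. The direction of a ray then contradicts Lemma \ref{right}. So all components are points, and they are interior extremal points of $C$ by Lemma \ref{point}. Since the soul has dimension at most two, $C$ has boundary. The concave function $|\partial C\,\cdot|$ takes its maximum at each of our points. There the direction to $\partial C$ is orthogonal to the maximum set, so by Lemma \ref{right} that set is a segment. It has only two extremal points.
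\end{proof}

\section{Parallel souls and surface fibers}

When equality holds in \eqref{C}, the soul can be seen at infinity.

\begin{lem}\label{parallel}
Let $Y$ be a non-compact non-negatively curved space without boundary, with asymptotic cone of dimension $k$. Assume that $S=C$ has no boundary and has dimension $n=\dim Y-k\ge1$. Let $P\subset Y$ be the part over a small ball about a regular point of the cone.
\begin{itemize}
\item[a)] $P$ is homotopy equivalent to a compact $n$-dimensional space $N$, in such a way that $\Psi$ becomes a finite branched covering $N\to S$. More precisely, it is a connected finite covering over the strained points of $S$, and the other fibers are no larger.
\item[b)] Suppose that $Y$ and $S$ are orientable and that the cone is $KS^1$. Let $\theta$ be the resulting $1$-dimensional class on the end of $Y$. If there is no prime $\ell$ for which $\theta$ mod $\ell$ extends to $Y^*$, then $P\to Y$ is a homotopy equivalence.
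\end{itemize}
\end{lem}

\begin{proof}
Fix a regular point $q\in S$. The directions of rays from $q$ lie in a space of dimension $k-1$, and map onto the link of the cone by a short map. By the area inequality, some regular point of the link has only finitely many preimages. Let $\gamma$ be one of them, and consider all rays $\gamma'$ which start on $S$ and stay at bounded distance from $\gamma$. They satisfy $\Psi(\gamma'(t))=\gamma'(0)$.

We use the rigidity of the distance from the boundary (\cite[Proposition 2.1]{Y2}, cf.\ \cite{SY}). If this distance is constant along a segment, then each shortest path from one endpoint to the boundary is a side of a flat rectangle over the segment. Apply this to the superlevel sets of $b_{\gamma'}$, which is constant on $S$. For each $s\in S$ we get a ray $\gamma''$ from $s$ with $|\gamma'(t)\gamma''(t)|\le|\gamma'(0)s|$. Taking $s=q$ shows that the distances of the $\gamma'$ from $\gamma$ are uniformly bounded.

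As $t\to\infty$, $(Y,\gamma(t))$ subconverges to a product $\R^k\times N$ with $\dim N\le n$, and $\Psi$ to a short map, which we still call $\Psi$. The points $\gamma'(t)$ converge to a compact set $O$ with the following lifting property:
$$\text{for $o\in O$ and $s\in S$ there is $o'\in O$ with } \Psi(o')=s \text{ and } |oo'|=|\Psi(o)s|.$$

Let $x$ be the projection to $\R^k$, and let $g(s)$ be the maximum of $|x|^2$ on $O\cap\Psi^{-1}(s)$. Lifting the two halves of a segment from a point over its midpoint shows that $g$ is convex. So $g$ is constant. Let $o$ be a maximum point over a regular point of $S$. Almost opposite segments in $S$ have almost opposite lifts at $o$. So $|x|^2$ has derivative zero along every lift from $o$. Since it cannot increase, $x$ is constant along these lifts. Replace $O$ by the closure of the set of its points which lie over regular points and satisfy $x=x(o)$. This set still has the lifting property, and it lies in a single copy of $N$.

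Let $o\in O$ lie over a strained point, with strainer $(a_j,a_j')$. Since $\Psi$ is short, the sets $O\cap\Psi^{-1}(a_j)$ and $O\cap\Psi^{-1}(a'_j)$ form an $n$-strainer at $o$. So the distances from the first $n$ of these sets form a chart of $N$ near $o$. By the lifting property, they agree on $O$ with the functions $|a_j\Psi(\cdot)|$, and they map $O$ onto a neighborhood of the image of $o$. Hence $O$ is a neighborhood of $o$ in $N$, and $\Psi$ is a homeomorphism near $o$.

Thus $O\to S$ is a finite covering over the strained points, and by the lifting property the other fibers are no larger. The rest of $O$ therefore has dimension at most $n-2$, and does not separate $N$. It follows that $O=N$ and that the covering is connected. Since $N$ is compact, the stability theorem identifies it with the fiber through $\gamma(t)$ of the strainer map which defines $P$. This proves (a).

In (b), the degree of $N\to S$ is, up to sign, the number of sheets. If a prime $\ell$ divides it, then $N$ bounds mod $\ell$ in $Y$. Such a chain, together with the half cylinder over $N$ in the end, is dual to an extension of $\theta$ to $Y^*$. So there is one sheet, and $N\to S$ is a homeomorphism.
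\end{proof}

For the rest of this section let $k=3$, so that $F$ is $S^2$ or $T^2$.

\begin{prop}\label{surface}
The pair $(b_1,b_2)$ of $B_x$ is stable, and is one of $(0,0)$, $(1,0)$, $(0,1)$, $(2,1)$. If $b_2\ne0$, then $x$ is an interior point and $h^*(B_x)\to h^*(F)$ is an isomorphism.
\end{prop}

\begin{proof}
We may assume that $B_x$ is not a disc, and let $Y$ be the blow-up. If $\dim Y=5$, then $B_x\simeq C$, and $C$ is a non-negatively curved space of dimension at most two. If $\dim Y=4$, then $C$ is a point, an interval or a circle, and the rank of $\cH^1$ is constant on its interior. In both cases the list follows.

By Corollary \ref{basic}(b), $x$ is an interior point as soon as $h^2(B_x)\to h^2(F)$ is non-zero. For the type $(2,1)$, Lemma \ref{index} gives $F=T^2$ and an isomorphism on $h^1$, and cup products give one on $h^2$. So assume that the type is $(0,1)$. By Lemma \ref{scales}, $F$ is the regular fiber of the $3$-dimensional asymptotic cone of $Y$.

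If $\dim Y=4$, then $C$ is an interval which meets $Z$ exactly in its endpoints. The space $Y$ is orientable, since a double cover of $B_x$ would have Euler characteristic $4$. At each endpoint, the rays show that $\dim A^*\ge2$. By Lemma \ref{point}(a), both endpoints lie on $\partial Y$. So $Z=\partial Y$ has two components, and $Y=I\times Y'$ with $Y'$ contractible. Since $F$ lies over a copy of $I$, the claim follows.

If $\dim Y=5$, then $C=S^2$, and $F\to C$ has non-zero degree by Lemma \ref{parallel}. So $x$ is an interior point, and it remains to exclude $F=T^2$. Suppose first that $T_x$ splits off a line, so that $Y=\R\times Y'$. As $Y'$ is a simply connected manifold, Lemma \ref{parallel}(b) gives $F\simeq S^2$. This proves the proposition at all points where the tangent cone splits off a line. In general this case applies at all points of $T_x$ other than the vertex. If $F=T^2$, their cores have type $(2,1)$ by Corollary \ref{basic}(c). Then $\chi(L_x)=0$, contradicting $\chi(L_x)=2\chi(B_x)=4$.
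\end{proof}

\begin{cor}\label{three}
Let $X$ be orientable, and hence a $3$-manifold with boundary.
\begin{itemize}
\item[a)] If $F=S^2$, then $\cH^1=0$, and $\cH^2$ is a local system on the interior and zero on $\partial X$.
\item[b)] If $F=T^2$, the sheaves $\cH^q$ are local systems on the interior outside a closed discrete set $E$ of extremal points, where the type is $(1,0)$. On $\partial X$ the cores are acyclic along an extremal subset $Q$ of dimension at most one. On $\partial X\setminus Q$ they have type $(1,0)$, and $\cH^1$ is a local system with monodromy $\pm1$, the signs being independent of $\K$.
\end{itemize}
\end{cor}

\begin{proof}
At an interior point $x$, the $\cH^q$ are local systems on $T_x$ minus its vertex, by Corollary \ref{basic}(c) and Proposition \ref{surface}. So $\chi(B_x)=\chi(L_x)/2=\chi(F)$. This gives (a), and the possible interior types in (b).

The closure of $E$ is extremal by Lemma \ref{index}, and no tangent cone at a point of $E$ splits off a line. So $E$ is closed and discrete. At a half space point the slice has boundary $T^2$, and thus $b_1=1$. This gives the statement about $Q$. Along $\partial X\setminus Q$, the line $\cH^1\subset h^1(F)$ is spanned by a primitive integral class. The monodromy of the regular fibers is integral, so it preserves this class up to sign.
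\end{proof}

\section{Relative cohomology and three-dimensional fibers}

We consider connected open sets $P\subset X$ for which $h^*(X,P)$ is the cohomology of one of the pairs $(W,F)$, $(W,B_x)$, $(W,\partial W)$ or $(V,\partial V)$. For the first of these we also allow the situation after Lemma \ref{scales}, where $F$ is the regular fiber of a cone of lower dimension. We call $P$ \emph{admissible} if the pair is $1$-connected.

\begin{prop}\label{stable}
If $k\ge3$ and $P$ is admissible, then $\dim h^2(X,P)$ is stable.
\end{prop}

\begin{proof}
We may pass to the orientation cover. If $k=5$, then $h^2(X,P)=H^2(X,P;\K)$ and we are done.

Otherwise remove from $X$ and $P$ the set $Z_0$ if $k=4$, and the set $E$ if $k=3$. The removed set has $h_c^q=0$ for $q\ge2$. By \eqref{dual}, this does not change $h^1(X,P)$ or $h^2(X,P)$.

On the interior $X^\circ$ of what remains, the $\cH^q$ are local systems. Put $P^\circ=P\cap X^\circ$, which is connected. We claim that $H^1(X^\circ,P^\circ;\cH^1)=0$. For $k=4$ the local system is trivial, and the group injects into $h^1(X,P)=0$. For $k=3$, covers of $X$ pull back to covers of $W$. So $\pi_1P\to\pi_1X$ is onto, and hence so is $\pi_1P^\circ\to\pi_1X^\circ$. This proves the claim. In the same way $H^1(X^\circ,P^\circ;\K)=0$.

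The spectral sequence now gives
$$h^1(X^\circ,P^\circ)=0,\qquad h^2(X^\circ,P^\circ)=H^2(X^\circ,P^\circ;\K).$$
All of these classes extend over the boundary, since it has a collar. By \eqref{dual},
$$h^2(X,P)\cong H^2(X^\circ,P^\circ;\K)\oplus h_c^3(\partial X\setminus P)^* .$$
The group $h_c^3(\partial X\setminus P)$ is $H^3_c(\partial X\setminus P;\K)$ if $F=S^1$, zero if $F=S^2$, and $H^2_c(\partial X\setminus(P\cup Q);\cH^1)$ if $F=T^2$. So both summands are cohomology groups of fixed spaces with coefficients in local systems defined over $\Q$.
\end{proof}

\begin{lem}\label{face}
Let $V$ be the $4$-dimensional slice of a limit $\R\times Y$. Assume that $(V,\partial V)$ is $1$-connected, or that $Y$ is a half line. Then $b_3(V)=0$, and $b_2(V)$ is stable and at most $1$.
\end{lem}

\begin{proof}
We have $b_3(V)=b_1(V,\partial V)=0$.

Suppose that $V$ is a mirror. Then $h^*(V)$ is the invariant part of $h^*(F)$ under an orientation reversing involution. From $\chi(V)=0$ and duality we get $b_1(F)=2b_2(V)+1$. A closed orientable $3$-manifold with virtually nilpotent fundamental group and odd first Betti number is $S^2\times S^1$ or flat. So $b_1(F)$ is stable and at most $3$, and we are done.

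So let $(V,\partial V)$ be $1$-connected. After blowing up we may assume that $\dim Y\ge2$. Stability follows from Proposition \ref{stable}, since $b_2(V)=b_2(V,\partial V)$. To prove the bound, we may pass to a cover of bounded degree.

If $V$ is a mapping torus, its fiber is a $3$-dimensional slice with $b_2=0$. This fiber is a core of a limit of dimension $\ge3$, so it has $b_1\le1$ by Section 2 and Proposition \ref{surface}. The Wang sequence gives $b_2(V)\le1$.

If $Y$ is orientable and simply connected with $\dim Y\ge3$, apply Proposition \ref{high}. If $Y$ is a plane, the $\cH^q$ are constant by Corollary \ref{three}, and $b_2(V)=1$. If $Y$ is a half plane and $F=S^2$, then $b_2(V)=0$. If $Y$ is a half plane and $F=T^2$, then $\chi(V)$ is the number of points of $Q$ in $Y$. These are corners of angle $\le\pi/2$, so there are at most two. Moreover $b_1(V)\le1$, with $b_1(V)=0$ if $Q\neq\emptyset$. Hence $b_2(V)=\chi(V)-1+b_1(V)\le1$.
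\end{proof}

For the rest of this section let $k=2$. At an interior point $x$, the link $L_x$ fibers over $S^1$ with fiber $F$. By Lemma \ref{index} and Corollary \ref{basic}(a), the image of $\pi_1F$ in $\pi_1B_x$ is normal, with cyclic quotient of bounded order $d_x$. The numbers $d_x$ make the interior of $X$ an orbifold. The next lemma says that the $\cH^q$ are the sheaves of invariants of orbifold local systems. It excludes fibers such as the cusp times a circle.

\begin{lem}\label{cusp}
If $x$ is an interior point, the $d_x$-fold cyclic cover $\hat B$ of $B_x$ satisfies $h^*(\hat B)\cong h^*(F)$.
\end{lem}

\begin{proof}
We may assume that $d_x=1$. Then the class $\theta$ on $L_x$ does not extend to $B_x$, either rationally or mod any prime. Moreover $h^3(B_x)\ne0$ and $\chi(B_x)=0$.

By Lemma \ref{scales}, the asymptotic cone of the blow-up $Y$ is a cone over a circle, with regular fiber $F$. Let $P\subset Y$ be the corresponding open set. Put $d=\dim Y$. Since $h^3(C)\ne0$, \eqref{C} and \eqref{vanish} give $\dim C=d-2$. By the transfer we may assume that $Y$ is orientable. Then $DY$ is an oriented rational homology manifold.

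The double has the same asymptotic cone as $Y$. Indeed, if $\partial Y\neq\emptyset$ then it is non-compact, so the reflection fixes a ray in the asymptotic cone of $DY$. As the quotient has no boundary, the reflection acts trivially.

The class $\theta$ comes from the end of $Y$. It extends neither to $Y$, nor mod $\ell$ to $Y^*$, since it would then extend to $B_x$. Hence $H_{d-2}(DY;\Q)\cong H^2_c(DY;\Q)\neq0$. So the double $S$ of $C$ is orientable and has no boundary. By Lemma \ref{parallel}, $DP\to DY$ is a homotopy equivalence. Taking invariant and anti-invariant parts, we see that $P\to Y$ and $(P,\partial P)\to(Y,\partial Y)$ induce isomorphisms in cohomology, with coefficients in any local system on $Y$.

It remains to see that $H^*(Y;\cH^q)\cong H^*(P;\cH^q)$ for $q>0$. For $d=5$ there is nothing to prove.

For $d=4$, the set $Z\cap C$ consists of $\partial C\subset\partial Y$ and finitely many interior points of $C$. Its Euler characteristic is $\chi(B_x)=0$, so there are no such points. Thus $Z=\partial Y$, and the claim follows.

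For $d=3$, $C$ is a circle in the interior of $Y$, or an interval which meets $\partial Y$ in its two endpoints. It contains no interior extremal point of $Y$, so $E=\emptyset$. If $C$ is a circle, then $\partial Y=\emptyset$ and the $\cH^q$ are local systems. If $C$ is an interval, then $Y$ and both components of $\partial Y$ are contractible. When the regular fiber of $Y$ is a torus, $\chi(B_x)=0$ shows that $Q$ contains neither endpoint, and so $Q=\emptyset$. Thus the $\cH^q$ are constant on the interior and on each boundary component, and the claim follows again.
\end{proof}

Next we look at the boundary. Near $x\in\partial X$ all interior points are strained, so the interior part of $B_x$ has the cohomology of $F$. The local cohomology of $\cC$ along $\partial X$ therefore vanishes in degrees $0$ and $1$. In degree $2$ it is a sheaf $\cG$ with stalks $h^2(B_x,F)$.

Outside a discrete set of \emph{corners}, the boundary points are strained in the direction of the boundary. Over each \emph{face} between corners, the pairs $(B_x,F)$ form a bundle with fiber $(V,F)$. There $\cG$ is locally constant with stalk $h^2(V,F)\cong h^2(V)^*$. By Lemma \ref{face} its rank is stable and at most one.

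\begin{lem}\label{corner}
Let $x$ be a corner, and let $\cG_1,\cG_2$ be the stalks on the adjacent faces. The kernel of $\cG_x\to\cG_1\oplus\cG_2$ has stable dimension. The image $I$ is either everything, or the graph of an isomorphism between two lines. Which case occurs does not depend on $\K$.
\end{lem}

\begin{proof}
Write $B=B_x$ and $L=L_x=V_1\cup_FV_2$. Then $h^1(L,F)=0$ and $h^2(L,F)=\cG_1\oplus\cG_2$. So the kernel is $h^2(B,L)$. Its dimension is stable by Corollary \ref{basic}(a) and Proposition \ref{stable}, applied to the blow-up.

Let $\Lambda\subset h^2(L)$ be the image of $h^2(B)$. It is Lagrangian, and $I$ is its preimage in $h^2(L,F)$. By the sequence $\cG_1\to h^2(L)\to h^2(V_2)$, the even number $b_2(L)$ is at most $2$. If it is $0$, then $I$ is everything. If it is $2$, both $\cG_j$ are lines which inject into $h^2(L)$, and their images are orthogonal. If one image equals $\Lambda=\Lambda^\perp$, so does the other, and $I$ is everything. Otherwise $I$ is a graph. Notice that $I$ is the annihilator of the image of $h^2(B)$ in $h^2(V_1)\oplus h^2(V_2)$. So $I$ is a graph exactly if $h^2(B)\to h^2(V_2)$ is non-zero.

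If $(B,F)$ is $1$-connected, then $\dim\cG_x$ is stable by Proposition \ref{stable}, applied to a limit $Y_l$ from Lemma \ref{scales}. Hence $\dim I$ is stable.

In general, $\pi_1F$ is normal in $\pi_1L$, so its image in $\pi_1B$ is normal. Let $\hat B$ be the corresponding cover. Its deck group $\Gamma$ has bounded order, and acts effectively on the limit cone $\hat T$ with quotient $T_x$. If $\Gamma\ne1$, there are two cases.

If $\hat T$ has no boundary, both faces are mirrors. By Lemma \ref{cusp}, $h^2(B)=h^2(F)^\Gamma$, and this group injects into $h^2(V_2)$. Its dimension is stable, because $F$ is $S^2\times S^1$ or flat.

If $\hat T$ is a sector, then $\Gamma=\Z_2$ exchanges its two faces, which are copies of $V_2$, say. Now $I$ is a graph exactly if the annihilator of $\hat I$ contains a non-zero invariant vector. This depends only on the character of $\hat I=\hat\cG_x/h^2(\hat B,\hat L)$. Both groups in this quotient have stable dimension, as we have seen, and so they have stable characters.
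\end{proof}

\begin{prop}\label{two}
If $k=2$ and $P$ is admissible, then
$$h^2(X,P)\cong H^2(X,P;\K)\oplus\{\text{sections of $\cG$ which vanish on }P\}.$$
Its dimension is stable, provided that each boundary circle of $X$ meets $P$ or has no corners.
\end{prop}

\begin{proof}
By the definition of $d_x$, orbifold covers of the interior $X^\circ$ pull back to covers of $W$. So $P^\circ\to X^\circ$ is onto on orbifold fundamental groups. By Lemma \ref{cusp} we get $H^1(X^\circ,P^\circ;\cH^1)=0$ and $H^0(X^\circ,P^\circ;\cH^q)=0$. The formula now follows as in Proposition \ref{stable}.

By Lemma \ref{corner}, the sections receive a stable contribution from the kernel at each corner. In addition there is one dimension for each maximal chain of faces with $\cG\neq0$, joined by graphs, which does not meet $P$. Such a chain can close up only on a circle without corners. There the monodromy is integral, so it is $\pm1$, independently of $\K$.
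\end{proof}

\section{Collapse to an interval and proof of Theorems A and B}

\begin{lem}\label{end}
Let $k=1$, and let $W$ be the core at an endpoint. Assume that $(W,F)$ is $1$-connected. Then $b_2(W,F)$ is stable, and for each $\K$ at least one of the following holds:
\begin{itemize}
\item[a)] $b_2(F)\le2$;
\item[b)] $\chi(F)=0$ and $b_2(W,F)\le1$.
\end{itemize}
\end{lem}

\begin{proof}
This is clear if $W$ is a disc. Otherwise let $Y$ be the blow-up. The complement $P$ of a large ball is admissible, and $F=\partial W$ lies over a large distance sphere $S_\infty$.

Let $\dim Y=2$. Since $\pi_1P\to\pi_1Y$ is onto, $Y$ is a half plane, a plane or a flat half cylinder. Stability follows from Proposition \ref{two}. For the half plane, $F=V_1\cup V_2$, and (a) follows from Lemma \ref{face}. In the other two cases $F$ fibers over a circle, and Proposition \ref{two} gives (b).

Let $\dim Y\ge3$. Stability follows from Proposition \ref{stable}. Both (a) and (b) descend from covers of bounded degree. If $W$ is a mapping torus, then $\chi(F)=0$, and $b_2(W,F)=b_3(W)\le1$ by Lemma \ref{face} and the Wang sequence. So we may assume that $Y$ is orientable and simply connected. If $\dim Y\ge4$, the image of $h^2(W)$ is Lagrangian in $h^2(F)$, and Proposition \ref{high} gives (a).

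Finally let $\dim Y=3$. By the soul theorem for $DY$, the surface $S_\infty$ is a sphere, a disc or an annulus. The annulus occurs only for the product of an interval and a plane. If the regular fiber of $Y$ is $S^2$, the spectral sequence gives (a). So let it be $T^2$. If $Q$ is bounded, then $\chi(F)=0$ and
$$b_1(F)\le b_1(S_\infty)+\dim H^0(S_\infty;\cH^1)\le2,$$
which gives (a). If $Q$ is unbounded, then $S_\infty$ is a disc and $b_1(F)=0$. So we have to show that $\chi(F)\le4$.

Rescale $Y$ by the diameters of larger and larger distance spheres. In the limit we get $\R\times N$ or $KN$, where $N$ is compact and non-negatively curved of dimension one or two, and $F$ lies over $N$. If $N$ is a circle, then $\chi(F)=0$. If $N$ is an interval, then $\chi(F)=\chi(V_1)+\chi(V_2)\le4$ by Lemma \ref{face}. If $N$ is a surface, $\chi(F)$ is the number of its boundary points with acyclic core. These are corners of angle $\le\pi/2$, so there are at most four.
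\end{proof}

\begin{proof}[Proof of Theorem A]
By Smale and Barden \cite{Sm,Ba}, the torsion subgroup of $H_2(M;\Z)$ has the form $G\oplus G$ or $G\oplus G\oplus\Z_2$, and only finitely many closed simply connected $5$-manifolds have a given $H_2$. By Gromov's theorem, the number of generators of $H_2$ is bounded. So it suffices to bound the exponent of $G$.

Suppose that this exponent tends to infinity along a sequence $M=(M_i)$. Then there is a field $\K$ of characteristic zero such that
\begin{equation}\label{jump}
b_2(M;\K)\ge b_2(M;\K_0)+2 .
\end{equation}
Scale up those $M_i$ whose diameter is less than one. The sequence then has a compact simply connected limit $X$ of dimension $k\ge1$.

Let $A$ be the regular fiber or a core of $X$. Since $M$ is simply connected, the pair $(M,A)$ is $1$-connected, and
$$b_2(M)=b_2(M,A)-b_1(A)+r,$$
where $r$ is the rank of $h^2(M)\to h^2(A)$. As $b_1(A)$ is smallest for $\K_0$, we contradict \eqref{jump} once we find $A$ such that $b_2(M,A)$ is stable and $r\le1$.

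If $k\ge3$, take $A=F$. Then $b_2(F)\le1$, and Proposition \ref{stable} applies.

If $k=2$ and $X$ is a disc, let $A$ be the core at a point of a face. Then $b_2(A)\le1$ by Lemma \ref{face}, and Proposition \ref{two} applies.

If $X$ is a $2$-sphere, take $A=F$. Proposition \ref{two} gives $b_2(M,F)=1$. Since $r\le b_2(F)=b_1(F)$, we get $b_2(M)\le1$, which again contradicts \eqref{jump}.

If $k=1$, then $X$ is an interval and $M=W_-\cup_FW_+$. Neither $W_\pm$ is a mirror, since $M$ has no double cover. By Lemma \ref{end},
$$b_2(M,F)=b_2(W_-,F)+b_2(W_+,F)$$
is stable. The image of $h^2(W_+)$ in $h^2(F)$ is Lagrangian, so $r\le b_2(F)/2$. We are done if (a) holds for one of the two ends. Otherwise (b) holds for both. Then the subspaces $h^1(W_\pm)\subset h^1(F)$ have codimension at most one. They intersect trivially, because $h^1(M)=0$. Hence $b_1(F)\le2$, and $\chi(F)=0$ gives $b_2(F)=2b_1(F)-2\le2$. So $r\le1$ in this case too.
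\end{proof}

\begin{proof}[Proof of Theorem B]
The manifold $\Sigma_q$ is a simply connected Seifert bundle over $\C\mathbb P^2$, branched with multiplicity $q$ along a smooth cubic. It has $H_2(\Sigma_q;\Z)=\Z_q\oplus\Z_q$ and carries a metric of positive Ricci curvature, see \cite{BG,Ko}. The bound on the Betti numbers follows by duality.

A manifold with non-negative or almost non-negative curvature has a metric with $\sec\ge-1$ and $\diam\le1$. By Theorem A, this is impossible for $\Sigma_q$ once $q^2>c(1)$.
\end{proof}

\end{document}
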